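\documentclass[10pt]{article}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ju}{[\bar u]}
\DeclareMathOperator{\dive}{div}
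\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\textbf{The Stability Criterion for Compressible Current-Vortex Sheets\\ and Failure of the Syrovatskii Condition in the Incompressible Limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which planar current-vortex sheets with non-collinear magnetic fields have no growing modes in 3D compressible ideal magnetohydrodynamics. The densities, sound speeds and field strengths are arbitrary. Apart from at most two undecided points, the stable velocity jumps form an explicit convex set. This set lies in a parallelogram that does not depend on the sound speeds, and it converges to that parallelogram in the incompressible limit. The parallelogram is strictly smaller than the ellipse given by Syrovatskii's incompressible criterion. For every unstable sheet we construct exact analytic solutions that start arbitrarily close to it and become singular in arbitrarily short time. Hence there is an open set of sheets that are stable in incompressible MHD and nonlinearly ill-posed at every positive Mach number.
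\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study two plasmas in contact along a free interface, each governed by the 3D compressible ideal magnetohydrodynamics (MHD) equations
\begin{equation}\label{MHD}
\begin{cases}
\rho D_tu=B\cdot\nabla B-\nabla P,\qquad P=p+\frac12|B|^2 &\text{in }\DD^\pm;\\
D_t\rho+\rho\dive u=0&\text{in }\DD^\pm;\\
D_tB=B\cdot\nabla u-B\dive u&\text{in }\DD^\pm;\\
\dive B=0&\text{in }\DD^\pm.
\end{cases}
\end{equation}
Here $\rho,u,B$ are the density, velocity and magnetic field, and $D_t=\p_t+u\cdot\nabla$. With $x'=(x_1,x_2)$, the two plasmas occupy $\DD^\pm=\{(t,x):\pm(x_3-\psi(t,x'))>0\}$. Each has a real analytic pressure law $p=p_\pm(\rho)$ with $p_\pm'>0$. Analyticity is used only for the nonlinear results.

A \emph{current-vortex sheet} is a solution that satisfies
\begin{equation}\label{BC}
\p_t\psi=u^\pm\cdot N,\qquad P^+=P^-,\qquad B^\pm\cdot N=0\qquad\text{on }x_3=\psi,
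\end{equation}
where $N=(-\p_1\psi,-\p_2\psi,1)$. The tangential velocity and magnetic field may jump. The velocity jump drives the Kelvin--Helmholtz instability, and magnetic tension opposes it.

\subsection{Planar compressible current-vortex sheets}

A \emph{planar sheet} consists of $\psi=0$ and constant states $(\bar\rho_\pm,\bar u_\pm,\bar B_\pm)$ with $\bar\rho_\pm>0$, horizontal $\bar u_\pm,\bar B_\pm$, and equal total pressures. Throughout we assume the non-collinearity condition
\begin{equation}\label{noncol}
\bar B_+\times\bar B_-\neq0 .
\end{equation}
On each side we write
\[
A=\bar B/\sqrt{\bar\rho},\qquad c=\sqrt{p'(\bar\rho)},\qquad V=\sqrt{c^2+|A|^2},\qquad \beta=c/V\in(0,1).
\]
Thus $A$ is the Alfv\'en velocity and $c$ is the sound speed. By \eqref{noncol}, the velocity jump has unique coordinates $\lambda_\pm$:
\[
\ju:=\bar u_+-\bar u_-=\lambda_+A_++\lambda_-A_- .
\]

Let $\xi\in\R^2$ and $\im\tau>0$. As we recall in Section \ref{sec2}, the linearized problem has a nonzero mode proportional to $e^{i(\xi\cdot x'-\tau t)}$ and decaying in $x_3$ if and only if the Lopatinskii determinant
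\begin{equation}\label{Ddef}
D(\tau,\xi)=G_+(\tau-\bar u_+\cdot\xi,\xi)+G_-(\tau-\bar u_-\cdot\xi,\xi)
\end{equation}
vanishes. Here
\begin{equation}\label{Gdef}
G(w,\xi)=\frac{\bar\rho\,(w^2-(A\cdot\xi)^2)}{m},\qquad m^2=|\xi|^2-\frac{w^4}{V^2w^2-c^2(A\cdot\xi)^2},\qquad \re m>0 .
\end{equation}

\begin{defn}
The planar sheet is \emph{unstable} if $D(\tau,\xi)=0$ for some $\xi\in\R^2$ and $\im\tau>0$. Otherwise it is \emph{stable}.
\end{defn}

These properties are also known as violent instability and neutral (or weak) stability. The same determinant governs the non-isentropic equations, because a growing mode carries no entropy perturbation.

\subsection{History and background}

For a single fluid with a free surface, the compressible and incompressible problems are treated under the same stability assumption, the Rayleigh--Taylor sign condition. Under this condition Lindblad--Luo \cite{LindbladLuo} justified the incompressible limit for the Euler equations, and Zhang \cite{Zhang19} did so for resistive MHD. For compressible ideal MHD, Trakhinin--Wang \cite{TW} proved local existence and Lindblad--Zhang \cite{LZ} proved estimates without loss of regularity. The present work started from \cite{Zhang19}, with the question of whether every stable incompressible free-boundary MHD flow remains stable under slight compressibility.

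For incompressible current-vortex sheets the stability criterion is classical. Syrovatskii \cite{Syr} and Axford \cite{Axford} showed that a planar sheet is stable exactly when $\ju$ lies in the ellipse
\[
\cE=\{\bar\rho_-\lambda_+^2+\bar\rho_+\lambda_-^2\le\bar\rho_++\bar\rho_-\};
\]
see \cite[\S71]{LL}. Morando--Trakhinin--Trebeschi \cite{MTT} proved linear estimates. Coulombel--Morando--Secchi--Trebeschi \cite{CMST} proved nonlinear estimates in the interior of the inscribed parallelogram
\[
\Pi_A=\{|\lambda_+|\le1,\ |\lambda_-|\le1\}.
\]
Sun--Wang--Zhang \cite{SWZ} then proved local well-posedness in the whole interior of $\cE$; see also Liu--Xin \cite{LX}.

For compressible sheets, Trakhinin \cite{T05} found a sufficient stability condition by means of a second symmetrization of \eqref{MHD}. In our notation it says that $\ju$ lies in the interior of
\[
\Pi_T=\{|\lambda_+|\le\beta_+,\ |\lambda_-|\le\beta_-\}.
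\]
The nonlinear existence theorems of Chen--Wang \cite{CW} and Trakhinin \cite{T09}, and the incompressible limit of Zhang \cite{Zhang24} without surface tension, rest on conditions of this type. Wang--Yu \cite{WY} analyzed the two-dimensional problem. In three dimensions, removing the radicals from $D=0$ gives an equation of degree ten that depends on all the parameters and on the direction of $\xi$. To our knowledge, no general necessary and sufficient condition has been found; see the discussion in \cite{T05,T09}.

The determinant \eqref{Ddef} has long been studied in plasma physics, for example by Fejer \cite{Fejer}. Work on special configurations, often numerical, found additional unstable bands below the classical threshold and related them to slow magnetosonic waves and negative-energy waves. See Duhau--Gratton \cite{DG}, Pu--Kivelson \cite{PK}, Ryutova \cite{Ryutova} and Gonz\'alez--Gratton \cite{GG}. That mechanism is theirs. Our contribution is the exact criterion for all parameters, its incompressible limit, and the nonlinear theorem.

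\subsection{The critical speeds and the stability region}

Let $|\xi|=1$. On each side define the Alfv\'en speed and the cusp speed in the direction $\xi$:
\[
a=|A\cdot\xi|,\qquad s=\beta a .
\]
For $g\ge0$ consider the cubic
\begin{equation}\label{cubic}
Q_g(z)=\bar\rho^2(z-a^2)^2(V^2z-c^2a^2)+g^2(z^2-V^2z+c^2a^2).
\end{equation}
By Lemma \ref{roots}, its roots $z_1(g)\le z_2(g)\le z_3(g)$ are real, and $z_1(g)\ge0$ for $g\le\bar\rho a^2$. We define the two \emph{critical speeds}
\begin{equation}\label{Mdef}
M_\pm(\xi)=\max_{0\le g\le\bar\rho_\mp a_\mp^2}\Big(\sqrt{z_3^\pm(g)}+\sqrt{z_1^\mp(g)}\Big)
\end{equation}
and the closed convex symmetric set
\begin{equation}\label{Sdef}
\cS=\Big\{\mathbf v\in\R^2:\ |\mathbf v\cdot\xi|\le\min\big(M_+(\xi),M_-(\xi)\big)\ \text{ for all }|\xi|=1\Big\}.
\end{equation}
To interpret $M_+$, consider neutral surface waves that are faster than $a_+$ relative to the upper plasma and slower than $s_-$ relative to the lower one. Then $M_+$ is the largest relative speed of the plasmas that allows such a wave.

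\subsection{Main results}

\begin{itemize}
\item \textbf{The stability criterion}
\end{itemize}

\begin{thm}\label{main}
Consider a planar sheet satisfying \eqref{noncol}.
\begin{enumerate}
\item[(i)] If $\ju\in\cS$, the sheet is stable.
\item[(ii)] If $\ju\notin\cS$, the sheet is unstable, with the possible exception of one pair of opposite points of $\p\Pi_A$. There is no exception if
\begin{equation}\label{noexc}
(1-\beta_\mp)\,|A_+\cdot A_-|<2|A_\pm|^2\qquad\text{for both choices of sign.}
\end{equation}
\item[(iii)] $\Pi_T\subset\operatorname{int}\cS$ and $\cS\subset\Pi_A$.
\end{enumerate}
In particular, whatever the pressure laws, the sheet is unstable as soon as
\[
\max\big(\sqrt{\bar\rho_+}\,|\bar B_-\times\ju|,\ \sqrt{\bar\rho_-}\,|\bar B_+\times\ju|\big)>|\bar B_+\times\bar B_-| .
\]
\end{thm}

\begin{itemize}
\item \textbf{Incompressible limit}
\end{itemize}

Fix the constant states and the values $p_\pm(\bar\rho_\pm)$. Let the pressure laws depend on a Mach number $\eps>0$, with $c_\pm=\bar c_\pm/\eps$. Write $\cS_\eps$ for the set \eqref{Sdef}.

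\begin{thm}\label{limit}
For small $\eps$ we have $(1-C\eps^2)\Pi_A\subset\cS_\eps\subset\Pi_A$. Moreover, for each $\delta>0$ there is $\eps_0>0$ with the following property. If $\eps<\eps_0$ and $\min(|\lambda_+|,|\lambda_-|)\le1-\delta$, then the sheet is stable if and only if $\ju\in\Pi_A$.
\end{thm}

\begin{rmk}
The limit of the compressible stability region is therefore $\Pi_A$, not $\cE$. The ratio of their areas is
\[
\frac{|\Pi_A|}{|\cE|}=\frac{4\sqrt{\bar\rho_+\bar\rho_-}}{\pi(\bar\rho_++\bar\rho_-)}\le\frac2\pi .
\]
For example, take $\bar\rho_\pm=1$, $\bar B_+=e_1$, $\bar B_-=e_2$ and $\ju=\frac65e_1$. This sheet satisfies the strict Syrovatskii condition, yet it is unstable for all finite sound speeds. There is no conflict with the incompressible theory: as $\eps\to0$, the unstable roots with $|\xi|=1$ leave every compact subset of $\{\im\tau>0\}$.
\end{rmk}

\begin{itemize}
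\item \textbf{Nonlinear ill-posedness}
\end{itemize}

Let $\cW$ be the Banach space of real functions $\sum_{k\ne0}\psi_ke^{ik\theta}$ with norm $\sum|k||\psi_k|$. We compare a solution with the planar sheet in the coordinates $(t,x',y)$, where $y=x_3-\psi(t,x')$.

\begin{thm}\label{nonlinear}
Suppose the planar sheet is unstable.
\begin{enumerate}
\item[(i)] There is $\xi\in\Z^2\setminus\{0\}$ such that, for every sufficiently small $\psi_*\in\cW$, problem \eqref{MHD}--\eqref{BC} has a solution for $t<0$ with these properties. It is $2\pi$-periodic in $x'$ and real analytic up to the interface on each side. As $t\to-\infty$ it converges exponentially to the planar sheet, with all derivatives. As $t\uparrow0$,
\[
\psi(t,x')\to\psi_*(\xi\cdot x')+\text{const}\qquad\text{in }C^1 .
\]
\item[(ii)] There are periodic real analytic solutions on intervals $[0,T_j)$ with $T_j\to0$, whose initial data converge to the planar sheet in every Sobolev norm, together with all initial time derivatives, and whose interfaces satisfy
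\[
\lim_{t\uparrow T_j}\|\psi_j(t)\|_{H^{1+\gamma}}=\infty\qquad\text{for every }\gamma>0 .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{fail}
Let $\ju\in\operatorname{int}\cE\setminus\Pi_A$. For every Mach number $\eps>0$ there is a real analytic solution of \eqref{MHD}--\eqref{BC} whose interface blows up in each $H^{1+\gamma}$, $\gamma>0$, before time $\eps$. At $t=0$, all its space-time derivatives of order at most $1/\eps$ differ from those of the planar sheet by at most $e^{-1/\eps}$ in $L^2\cap L^\infty$.
\end{cor}

Thus the Syrovatskii condition cannot give Sobolev a priori estimates for the compressible problem, however well prepared the data are. A restriction to $\Pi_A$, as in \cite{Zhang24}, is unavoidable.

\begin{rmk}
We do not prove nonlinear existence in $\operatorname{int}\cS\setminus\operatorname{int}\Pi_T$; there we show only that no mode grows. We do not treat collinear fields, and we do not decide the exceptional pair in Theorem \ref{main}(ii).
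\end{rmk}

\subsection{Strategies and difficulties}

\noindent\textbf{Counting roots by their phase.}
The polynomial of degree ten has spurious roots and hides the structure of \eqref{Ddef}. We use instead the holomorphic function $L=\log(-G_+/G_-)$. On the real axis, $\im L$ is a step function with values in $\frac\pi2\Z$. In the relevant range it is negative on at most two intervals, and the argument principle assigns one root to each. The inequality $|\ju\cdot\xi|\le M_\pm$ forces the corresponding root to be real.

\medskip
\noindent\textbf{Turning the wave vector.}
For a fixed direction $\xi$, the unstable range of speeds just above $M_\pm$ can be very narrow, and stability may return beyond it. However, $\ju\cdot\xi$ vanishes in some direction. So if $|\ju\cdot\xi|$ exceeds $M_\pm$ somewhere, it must cross $M_\pm$ as $\xi$ turns. At the crossing, real roots collide and leave the real axis.

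\medskip
\noindent\textbf{Why the limit is singular.}
Section \ref{sec5} shows that, as $\eps\to0$, $\max(M_+,M_-)$ tends to Syrovatskii's threshold, whereas $\min(M_+,M_-)$ tends to $a_++a_-$. The incompressible determinant detects only the larger critical speed.

\medskip
\noindent\textbf{The nonlinear construction.}
We solve backward in time in a Wiener-type algebra, as Duchon--Robert \cite{DR} and Caflisch--Orellana \cite{CO} did for incompressible vortex sheets. Here there is no closed equation for the interface, the boundary is characteristic, and every harmonic of an unstable mode is resonant. We therefore superpose exponentials whose complex frequencies lie in a cone on which the interior problem loses no derivative. Cauchy's formula then moves the resonant frequencies away from the zeros of $D$.

\medskip
\noindent\textbf{Outline of the paper.}
Section \ref{sec2} derives \eqref{Ddef} and studies $G$. Sections \ref{sec3} and \ref{sec4} treat the absence and the presence of growing modes. Section \ref{sec5} proves Theorems \ref{main} and \ref{limit}. Section \ref{sec6} proves Theorem \ref{nonlinear} and Corollary \ref{fail}.

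\section{Preliminaries on the linearized equations}\label{sec2}

\subsection{Reduction to a system of ODEs}

Use the coordinates $(t,x',y)$, and on each side write
\[
\rho=\bar\rho(1+\sigma),\qquad u=\bar u+v,\qquad B=\bar B+\sqrt{\bar\rho}\,b,\qquad q=c^2\sigma+A\cdot b .
\]
Then $\bar\rho q$ is the linearized total pressure. For functions proportional to $e^{i(\xi\cdot x'-\tau t)}$, put $w=\tau-\bar u\cdot\xi$, $\alpha=A\cdot\xi$ and $\nabla=(i\xi,\p_y)$. With source terms, the linearized evolution equations on $\pm y>0$ are
\begin{equation}\label{lin}
-iw\sigma+\nabla\cdot v=F_1,\qquad -iwv+\nabla q-i\alpha b=F_2,\qquad -iwb-i\alpha v+A\,\nabla\cdot v=F_3 .
\end{equation}
The linearized kinematic and pressure conditions at $y=0$ are
\begin{equation}\label{linbc}
-iw_\pm\psi-v_3^\pm=h_\pm,\qquad \bar\rho_+q^+-\bar\rho_-q^-=h_0 .
\end{equation}

\begin{lem}\label{reduce}
Let $\im\tau>0$. Then $m^2\notin(-\infty,0]$, so \eqref{Gdef} defines $m$ and $G$. System \eqref{lin} is equivalent to
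\begin{equation}\label{alg}
\sigma\simeq\frac{w^2q}{V^2w^2-c^2\alpha^2},\qquad (v_1,v_2)\simeq\frac{w\,(\xi q-\alpha A\sigma)}{w^2-\alpha^2},\qquad b\simeq A\sigma-\frac\alpha wv,
\end{equation}
\begin{equation}\label{ode}
\p_y\binom{v_3}{q}\simeq\mathsf M\binom{v_3}{q},\qquad
\mathsf M=\begin{pmatrix}0&-\dfrac{iwm^2}{w^2-\alpha^2}\\[2mm] \dfrac{i(w^2-\alpha^2)}{w}&0\end{pmatrix}.
\end{equation}
Here $\simeq$ denotes equality up to a linear combination of the components of $F$. Its coefficients are continuous in $(\tau,\xi)$, and homogeneous of degree $-1$ in \eqref{alg} and of degree $0$ in \eqref{ode}.
\end{lem}

\begin{proof}
The denominators do not vanish, because $w\notin\R$. Suppose $m^2\le0$ and set $k^2=|\xi|^2-m^2\ge|\xi|^2$. Then
\[
w^4-V^2k^2w^2+c^2\alpha^2k^2=0 .
\]
Since $V^4k^2\ge4c^2|A|^2k^2\ge4c^2\alpha^2$, this forces $w^2\ge0$, a contradiction.

Eliminating $\nabla\cdot v$ between the first and third equations of \eqref{lin} gives the formula for $b$. The second equation becomes
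\[
-i\,\frac{w^2-\alpha^2}{w}\,v+\nabla q-i\alpha A\sigma\simeq0 .
\]
Its horizontal part gives $(v_1,v_2)$, and its vertical part gives $\p_yq$. Substituting $(v_1,v_2)$ into $q\simeq V^2\sigma-\frac\alpha wA\cdot v$ gives $\sigma$. Finally, the first equation gives
\[
\p_yv_3\simeq-iw\,\frac{|\xi|^2q-w^2\sigma}{w^2-\alpha^2}\simeq-\frac{iwm^2}{w^2-\alpha^2}\,q .
\]
Each step is reversible.
\end{proof}

We have $\mathsf M^2=m^2I$. Hence the decaying solutions with $F=0$ and $h_\pm=0$ are the multiples of one mode $\mathbf e(\tau,\xi)$, given by \eqref{alg} and
\begin{equation}\label{mode}
\psi=1,\qquad v_3^\pm=-iw_\pm e^{-m_\pm|y|},\qquad \bar\rho_\pm q^\pm=\mp G_\pm e^{-m_\pm|y|}.
\end{equation}
This mode satisfies the linearized constraints $\nabla\cdot b=0$ and $b_3|_{y=0}=i\alpha\psi$. Its pressure jump is $-D(\tau,\xi)$, which justifies \eqref{Ddef}.

The determinant is continuous, holomorphic in $\tau$, and homogeneous of degree one. It satisfies
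\begin{equation}\label{Dsym}
D(-\bar\tau,-\xi)=\overline{D(\tau,\xi)},\qquad D(\tau,0)=i(\bar\rho_+V_++\bar\rho_-V_-)\,\tau .
\end{equation}
By homogeneity and the second formula, $D(\cdot,\xi)$ never vanishes identically. By Hurwitz's theorem, its zeros persist under small changes of $\xi$ and $\bar u_\pm$.

When we look for zeros, \eqref{Dsym} allows us to assume $|\xi|=1$ and $U:=(\bar u_--\bar u_+)\cdot\xi\ge0$. With $w=\tau-\bar u_+\cdot\xi$, the determinant becomes
\begin{equation}\label{ddef}
d(w)=G_+(w)+G_-(w-U),\qquad U=|\ju\cdot\xi| .
\end{equation}

\subsection{The function $G$}

We work on one side, with $|\xi|=1$. Define the slow and fast speeds $0\le\ell\le f$ by
\[
\Lambda(z):=z^2-V^2z+c^2a^2=(z-\ell^2)(z-f^2).
\]
With $z=w^2$ we have
\begin{equation}\label{Gsq}
m^2=-\frac{\Lambda(z)}{V^2(z-s^2)},\qquad G^2=-\frac{\bar\rho^2V^2(z-a^2)^2(z-s^2)}{\Lambda(z)} .
\end{equation}
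We call $\xi$ \emph{generic} for this side if $0<a<|A|$.

\begin{lem}\label{roots}
\begin{enumerate}
\item[(a)] We have $0\le s\le\ell\le a\le f$, with strict inequalities if $\xi$ is generic.
\item[(b)] The roots of $Q_g$ are real and continuous in $(g,\xi)$, and
\[
z_1\le s^2,\qquad \ell^2\le z_2\le a^2\le z_3\le f^2,\qquad z_1(0)=s^2,\qquad z_3(0)=a^2 .
\]
If $a>0$ and $g>0$, then $z_1<s^2$, and $z_1\ge0$ exactly when $g\le\bar\rho a^2$. If $\xi$ is generic and $g>0$, then $z_3>a^2$. Whenever $z_3>a^2$, we have $z_3<f^2$.
\item[(c)] $G$ extends holomorphically across $(a,f)$, where it is positive, and across $(-s,s)$, where it is negative. The extensions depend continuously on $\xi$. For $g>0$, a point $x\in(a,f)$ satisfies $G(x)=g$ exactly when $x^2=z_3(g)$, and a point $x\in(-s,s)$ satisfies $G(x)=-g$ exactly when $x^2=z_1(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $\Lambda(s^2)=s^4$, $\Lambda(a^2)=a^2(a^2-|A|^2)$ and $s=\beta a$.

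For generic $\xi$ and $g>0$, the cubic $Q_g$ is positive at $s^2,\ell^2,f^2$ and negative at $a^2$. This locates its three roots. Its leading coefficient is a positive constant, so the weak inequalities hold in general by continuity. For $a>0$, the statements about $z_1$ follow from
\[
Q_g(s^2)=g^2s^4,\qquad Q_g(0)=c^2a^2(g^2-\bar\rho^2a^4).
\]
If $z_3>a^2$, then $f>a$, so $Q_g(f^2)>0$ and $z_3\ne f^2$.

For (c), formula \eqref{Gsq} shows that $m^2>0$ on both intervals. It also shows that $G(x)^2=g^2$ is equivalent there to $Q_g(x^2)=0$. Now apply (b).
\end{proof}

\begin{lem}\label{phase}
Let $\xi$ be generic. On $\{\im w>0\}$, $G$ has a bounded harmonic argument $\vartheta$ with the following properties.
\begin{enumerate}
\item[(a)] $\vartheta(-\bar w)=2\pi-\vartheta(w)$, and $\vartheta(w)=\frac\pi2+\arg w+o(1)$ as $|w|\to\infty$.
\item[(b)] Its boundary values are at least $\pi$ for $x<0$, and
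\[
\begin{array}{c|ccccc}
x&(-s,s)&(s,\ell)&(\ell,a)&(a,f)&(f,\infty)\\ \hline
\vartheta(x)&\pi&\pi/2&\pi&0&\pi/2
\end{array}
\]
\item[(c)] $0<\vartheta(w)<\pi$ if $\re w>0$.
\end{enumerate}
Moreover, $|G|\to0$ at $\pm s,\pm a$, and $|G|\to\infty$ at $\pm\ell,\pm f$.
\end{lem}

\begin{proof}
With principal square roots,
\[
G(w)=i\bar\rho V\prod_\pm\frac{(w\pm a)(w\pm s)^{1/2}}{(w\pm\ell)^{1/2}(w\pm f)^{1/2}} .
\]
Indeed, the two sides have the same square by \eqref{Gsq}, and both are negative on the positive imaginary axis. Take
\[
\vartheta(w)=\frac\pi2+\sum_\pm\Big(\arg(w\pm a)+\frac12\arg(w\pm s)-\frac12\arg(w\pm\ell)-\frac12\arg(w\pm f)\Big).
\]
Parts (a), (b) and the last assertion can be read off. On the boundary of the first quadrant, $\vartheta$ takes values in $[0,\pi]$, and it is not constant. The maximum principle for bounded harmonic functions gives (c).
\end{proof}

\begin{lem}\label{Mprop}
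The function $M_+$ is even, continuous and positive, and $M_+\ge a_++s_-$. If $a_-=0$, then $M_+=a_+$. If $a_->0$ and $a_+<|A_+|$, then $M_+>a_++s_-$. The same holds with the signs exchanged.
\end{lem}

\begin{proof}
Continuity follows from Lemma \ref{roots}(b). Taking $g=0$ gives $M_+\ge a_++s_-$, which is positive by \eqref{noncol}. If $a_-=0$, only $g=0$ is allowed.

Suppose $a_->0$ and $a_+<|A_+|$, and let $g\downarrow0$. On the lower side, $s_-^2$ is a positive simple root of $Q_0$. Hence $\sqrt{z_1^-(g)}=s_--O(g^2)$.

On the upper side, if $a_+>0$ then $\Lambda(a_+^2)<0$, and \eqref{cubic} gives $z_3^+(g)-a_+^2\sim Cg$ with $C>0$. If $a_+=0$, then $z_3^+$ is the positive root of $\bar\rho_+^2V_+^2z^2=g^2(V_+^2-z)$, and the same conclusion holds. So the expression in \eqref{Mdef} exceeds $a_++s_-$ for small $g>0$.
\end{proof}

\section{Absence of growing modes below the critical speeds}\label{sec3}

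\begin{prop}\label{stable}
Let $|\xi|=1$ and $0\le U\le\min(M_+,M_-,a_++a_-)$. Then $d$ has no zero with $\im w>0$.
\end{prop}

\begin{proof}
Zeros persist under small changes of $(\xi,U)$, and the minimum above is continuous and positive. We may therefore assume that $\xi$ is generic for both sides and that
\[
0<U<\min(M_+,M_-,a_++a_-).
\]
We may also assume that the following sixteen \emph{singular points} are distinct:
\[
\pm s_+,\ \pm\ell_+,\ \pm a_+,\ \pm f_+,\qquad U\pm s_-,\ U\pm\ell_-,\ U\pm a_-,\ U\pm f_- .
\]

\medskip
\noindent\textbf{Step 1: The logarithm.}
Let $L$ be the holomorphic logarithm of $-G_+(w)/G_-(w-U)$ given by
\begin{equation}\label{Ldef}
\re L=\log\frac{|G_+(w)|}{|G_-(w-U)|},\qquad
\im L=\vartheta_+(w)+\vartheta_-(U-\bar w)-\pi .
\end{equation}
The second expression equals $\vartheta_+(w)-\vartheta_-(w-U)+\pi$ by Lemma \ref{phase}(a).

By Lemma \ref{phase}(a) and (c), $\im d<0$ if $\re w\le0$, and $\im d>0$ if $\re w\ge U$. So the zeros of $d$ lie in the strip $0<\re w<U$. In that strip $|\im L|<\pi$. Therefore every zero of $d$ is a zero of $L$.

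\medskip
\noindent\textbf{Step 2: Boundary values.}
At a non-singular real point $x$, we have $\im L<0$ exactly when one of $\vartheta_+(x)$, $\vartheta_-(U-x)$ is $0$ and the other is $0$ or $\pi/2$. Since $U<a_++a_-$, the inequalities $x>a_+$ and $U-x>a_-$ cannot both hold. By Lemma \ref{phase}(b), the set where $\im L<0$ is thus the union of the disjoint, possibly empty, intervals
\[
I_+=\{a_+<x<f_+,\ \ s_-<U-x<\ell_-\},\qquad I_-=\{s_+<x<\ell_+,\ \ a_-<U-x<f_-\}.
\]
On both, $\im L=-\pi/2$. Let $\nu\in\{0,1,2\}$ be the number of these intervals that are non-empty.

At the left endpoint of $I_+$, either $x=a_+$ or $U-x=\ell_-$. In both cases $\re L\to-\infty$. At its right endpoint, either $x=f_+$ or $U-x=s_-$, and $\re L\to+\infty$. The same limits hold for $I_-$: its left endpoint has $x=s_+$ or $U-x=f_-$, and its right endpoint has $x=\ell_+$ or $U-x=a_-$.

\medskip
\noindent\textbf{Step 3: The argument principle.}
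Let $0<\delta<\pi/2$. We claim that
\begin{equation}\label{count}
L(w)=-i\delta\quad\text{has exactly $\nu$ solutions in }\{\im w>0\},
\end{equation}
counted with multiplicity.

Take a large upper half-disc and remove small half-discs about the singular points. We compute the winding number of the image of its boundary about $-i\delta$ by counting signed crossings of the ray $\{-ir:r\ge\delta\}$. The large semicircle gives no crossing, because $\im L\to\pi$ at infinity. The small semicircles give none, because $|\re L|\to\infty$ at each singular point. On the real axis, crossings occur only on $I_\pm$. Along each non-empty $I_\pm$, the image lies on the line $\im L=-\pi/2$ and runs from the left of the ray to its right. This contributes $+1$, and \eqref{count} follows.

\medskip
\noindent\textbf{Step 4: The real roots account for all solutions.}
Suppose $I_+\ne\emptyset$. Then $a_++s_-<U<M_+$. By the intermediate value theorem,
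\[
U=\sqrt{z_3^+(g)}+\sqrt{z_1^-(g)}\qquad\text{for some }0<g\le\bar\rho_-a_-^2 .
\]
By Lemma \ref{roots}, $x=\sqrt{z_3^+(g)}$ is a zero of $d$ in the interval
\[
J_+=\{a_+<x<f_+,\ \ |U-x|<s_-\}.
\]
On $J_+$ the function $L$ is real and analytic, and it vanishes at this point. The left endpoint of $J_+$ is $U-s_-$, where $L\to+\infty$. Hence the first zero $x_+$ of $L$ in $J_+$ satisfies $L'(x_+)\le0$.

Similarly, if $I_-\ne\emptyset$, then $s_++a_-<U<M_-$, and $L$ has a zero in
\[
J_-=\{|x|<s_+,\ \ a_-<U-x<f_-\}.
\]
The right endpoint of $J_-$ is $s_+$, where $L\to-\infty$. Hence the last zero $x_-$ in $J_-$ satisfies $L'(x_-)\le0$. The intervals $J_+$ and $J_-$ are disjoint.

Near $x_\pm$ write $L=C\chi(w)^j$. Here $C$ is real and nonzero, and $\chi$ is a local holomorphic coordinate that is real on the real axis, with $\chi(x_\pm)=0$ and $\chi'(x_\pm)>0$. Either $j=1$ and $C<0$, or $j\ge2$. In both cases $C\chi^j=-i\delta$ has a solution with $0<\arg\chi<\pi$. So for small $\delta$, the equation $L=-i\delta$ has a solution in the upper half-plane that tends to $x_\pm$ as $\delta\to0$.

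We have found $\nu$ distinct solutions that approach the real axis. By the open mapping theorem, a zero of $L$ in $\{\im w>0\}$ would give one more solution for small $\delta$. This contradicts \eqref{count}.
\end{proof}

\section{Growing modes beyond the critical speeds}\label{sec4}

We identify $\xi$ with $-\xi$ and work on the resulting circle of directions. Put
\[
U(\xi)=|\ju\cdot\xi|,\qquad \cO_\pm=\{\xi:U(\xi)>M_\pm(\xi)\}.
\]
The sets $\cO_\pm$ are open, and $\ju\in\cS$ exactly when both are empty. We state the results for $\cO_+$. Those for $\cO_-$ follow by exchanging the two plasmas.

\begin{lem}\label{collision}
If $\cO_+$ has a boundary point $\xi_*$ at which $M_+>a_++s_-$, then the sheet is unstable.
\end{lem}

\begin{proof}
At $\xi_*$ we have $U=M_+$. Let $g$ attain the maximum in \eqref{Mdef}. Since $M_+>a_++s_-$ and $z_1^-\le s_-^2$, we have $z_3^+(g)>a_+^2$. In particular $g>0$, and hence $a_->0$. By Lemma \ref{roots}, the point $x_*=\sqrt{z_3^+(g)}$ satisfies
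\begin{equation}\label{open}
a_+<x_*<f_+,\qquad |U-x_*|<s_-,
\end{equation}
and $d(x_*)=0$.

For $\xi$ near $\xi_*$, the function $d$ extends holomorphically to a fixed small disc about $x_*$. The extension is real on the real axis and continuous in $\xi$. We may assume that \eqref{open} holds at every real point of this disc. By Hurwitz's theorem, $d$ has a zero in the disc for all $\xi$ near $\xi_*$.

Take such a $\xi$ in $\cO_+$, and suppose the zero $x$ is real. Set $g=G_+(x)=-G_-(x-U)>0$. Lemma \ref{roots} gives $x^2=z_3^+(g)$, $(U-x)^2=z_1^-(g)$ and $g\le\bar\rho_-a_-^2$. Hence
\[
U\le x+|U-x|\le M_+(\xi),
\]
which is false. So the zero is not real. Its conjugate is also a zero, and one of the two lies in the upper half-plane.
\end{proof}

\begin{prop}\label{unstable}
Suppose that $\cO_+\ne\emptyset$ and that the sheet is stable. Then $|\lambda_+|=1$, $A_+\cdot A_-\neq0$, and
\begin{equation}\label{exception}
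-\lambda_+\lambda_-\,A_+\cdot A_-=2|A_+|^2+\beta_-|A_+\cdot A_-| .
\end{equation}
\end{prop}

\begin{proof}
In the direction orthogonal to $\ju$ we have $U=0<M_+$. So the complement of $\cO_+$ contains an arc, and $\cO_+$ has at least two boundary points. By Lemma \ref{collision}, each of them satisfies
\begin{equation}\label{pinch}
U=M_+=a_++s_- .
\end{equation}
By Lemma \ref{Mprop}, this is possible only at the directions $\xi_1\perp A_-$ and $\xi_2=A_+/|A_+|$. These two directions are therefore distinct, which means $A_+\cdot A_-\ne0$, and \eqref{pinch} holds at both.

At $\xi_1$, \eqref{pinch} gives $|\lambda_+|=1$. At $\xi_2$ it then gives
\[
\big|\,|A_+|^2+\lambda_+\lambda_-\,A_+\cdot A_-\big|=|A_+|^2+\beta_-|A_+\cdot A_-| .
\]
If the expression inside the absolute value on the left is positive, then $|\lambda_-|=\beta_-$. In that case $U\le a_++s_-\le M_+$ in every direction, contrary to $\cO_+\neq\emptyset$. So the expression is negative, and \eqref{exception} follows.
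\end{proof}

\section{Summary of the criterion and the incompressible limit}\label{sec5}

\subsection{The stability criterion}

\begin{proof}[Proof of Theorem \ref{main}]
(iii) In the direction $\xi\perp A_\mp$ we have $U=|\lambda_\pm|a_\pm$ and $M_\pm=a_\pm>0$. Therefore
\begin{equation}\label{side}
|\lambda_\pm|>1\quad\Longrightarrow\quad\cO_\pm\ne\emptyset .
\end{equation}
This proves $\cS\subset\Pi_A$.

Next, $M_+>s_++s_-$ in every direction. If $a_+>0$, this follows from $M_+\ge a_++s_-$. If $a_+=0$, it is the strict inequality in Lemma \ref{Mprop}. Likewise $M_->s_++s_-$. For $\ju\in\Pi_T$ we have $U\le s_++s_-$, so compactness of the circle gives $\Pi_T\subset\operatorname{int}\cS$.

(i) If $\ju\in\cS$, then $\ju\in\Pi_A$. Hence $U\le\min(M_+,M_-,a_++a_-)$ in every direction, and Proposition \ref{stable} applies.

(ii) Suppose the sheet is stable. By \eqref{side} and Proposition \ref{unstable}, $|\lambda_\pm|\le1$. If $\ju\notin\cS$, then one of $\cO_\pm$ is non-empty, say $\cO_+$. Proposition \ref{unstable} then determines $\ju$ up to sign and places it on $\p\Pi_A$. Since $|\lambda_-|\le1$, \eqref{exception} also gives
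\[
(1-\beta_-)|A_+\cdot A_-|\ge2|A_+|^2 ,
\]
which violates \eqref{noexc}. By the Cauchy--Schwarz inequality, this inequality and its counterpart for $\cO_-$ cannot both hold. So there is at most one exceptional pair.

The last assertion follows from $\sqrt{\bar\rho_\pm}\,|\bar B_\mp\times\ju|=|\lambda_\pm|\,|\bar B_+\times\bar B_-|$.
\end{proof}

\subsection{Incompressible limit}

\begin{proof}[Proof of Theorem \ref{limit}]
Since $\beta_\pm=1-O(\eps^2)$, the inclusions follow from Theorem \ref{main}(iii).

As $\eps\to0$, the cubic $c^{-2}Q_g$ converges to $\bar\rho^2(z-a^2)^3-g^2(z-a^2)$, whose roots are $a^2$ and $a^2\pm g/\bar\rho$. Hence $M_\pm$ converges uniformly in $\xi$ to
\[
M_\pm^0=\max_{0\le g\le\bar\rho_\mp a_\mp^2}\Big(\sqrt{a_\pm^2+g/\bar\rho_\pm}+\sqrt{a_\mp^2-g/\bar\rho_\mp}\Big).
\]

The sheet is unstable outside $\Pi_A$. So let $\ju\in\Pi_A$ with, say, $|\lambda_-|\le1-\delta$. Then $U\le a_++(1-\delta)a_-$. Once $\beta_-\ge1-\delta$, this is at most $M_+$.

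We also have $M_-^0\ge a_++a_-$. Where $a_-=0$ the inequality is strict, as one sees by taking $g>0$ small. Thus $M_-^0>a_++(1-\delta)a_-$ on the whole circle. By uniform convergence, $U\le M_-$ for small $\eps$. Hence $\ju\in\cS_\eps$.
\end{proof}

\begin{rmk}
The function $g\mapsto\sqrt{a_+^2+g/\bar\rho_+}+\sqrt{a_-^2-g/\bar\rho_-}$ is concave. Its maxima over $g\ge0$ and over $g\le0$ are $M_+^0$ and $M_-^0$. Consequently
\[
\min(M_+^0,M_-^0)=a_++a_-,\qquad
\max(M_+^0,M_-^0)^2=\Big(\frac1{\bar\rho_+}+\frac1{\bar\rho_-}\Big)\big(\bar\rho_+a_+^2+\bar\rho_-a_-^2\big).
\]
The minimum is the support function of $\Pi_A$, and the maximum is the support function of $\cE$.
\end{rmk}

\section{Construction of the singular solutions}\label{sec6}

In this section the planar sheet is unstable.

\subsection{Function spaces}

The unstable wave vectors form an open cone, so we can fix an unstable $\xi\in\Z^2$. The zeros of $D(\cdot,\xi)$ are zeros of the rational function $G_+^2-G_-^2$. This function is not identically zero: otherwise $D\equiv0$ or $D\equiv2G_+$, and $G_+$ has no zeros. Hence $D(\cdot,\xi)$ has finitely many zeros $\omega_1,\dots,\omega_J$ in the upper half-plane.

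Choose $r>0$ such that the closed discs of radius $2r$ about the $\omega_l$ are disjoint and lie in the upper half-plane. Set
\[
\cK=\big\{(\tau,k)\in\C\times\Z:\ \im\tau\ge\kappa\,(1+|k|+|\re\tau|)\big\}.
\]
We take $\kappa>0$ so small that $(k\omega,k)\in\cK$ whenever $k\ge1$ and $\omega$ lies in one of these discs. The set $\cK$ is closed under addition and under the reflection $(\tau,k)\mapsto(-\bar\tau,-k)$. Write
\[
n=\im\tau\ge\kappa,\qquad\theta=\xi\cdot x',\qquad E_{\tau,k}=e^{i(k\theta-\tau t)},
\]
so that $|E_{\tau,k}|=e^{nt}$.

From now on, the quantities of Section \ref{sec2} are evaluated at $(\tau,k\xi)$. For $(\tau,k)\in\cK$, the point $n^{-1}(\tau,k\xi)$ stays in a compact subset of $\{\im\tau>0\}\times\R^2$. By homogeneity, there are $c_0,C_0>0$ such that on both sides
\begin{equation}\label{elliptic}
\re m\ge2c_0n,\qquad |\mathsf M_{12}|,\ |\mathsf M_{21}|\ge c_0n,\qquad|\mathsf M|\le C_0n .
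\end{equation}
Put $\mu=c_0\kappa$ and $K=2C_0$. For a function $\phi$ on a half-line $\pm y\ge0$, define
\[
|\phi|_n=\sup_{l\ge0}\ \sup_y\ (Kn)^{-l}e^{\mu|y|}\,|\p_y^l\phi(y)| .
\]

For $j\in\Z$, let $\cA^j_\pm$ consist of the functions on $\{t<0,\ \pm y\ge0\}$ that have a representation
\begin{equation}\label{rep}
\phi(t,\theta,y)=\int_SE_{\tau(\zeta),k(\zeta)}(t,\theta)\,\hat\phi(\zeta,y)\,d\zeta,\qquad \int_Sn^j\,|\hat\phi(\zeta,\cdot)|_n\,d\zeta<\infty .
\end{equation}
Here $(S,d\zeta)$ is any $\sigma$-finite measure space, the maps $(\tau,k):S\to\cK$ and $\hat\phi$ are measurable, and $n=\im\tau(\zeta)$. The norm $\|\phi\|_j$ is the infimum of the last integral over all representations. The spaces $\cB^j$ of functions of $(t,\theta)$ are defined in the same way, with scalar $\hat\phi$. Representations are not unique, and we shall use this freedom.

\begin{lem}\label{spaces}
\begin{enumerate}
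\item[(a)] $\cA^j_\pm$ and $\cB^j$ are Banach spaces, invariant under complex conjugation. Their elements are real analytic for $t<0$. For $t\le-1$, each of their derivatives is $O(e^{\kappa t/2})$, with an additional factor $e^{-\mu|y|}$ in the case of $\cA^j_\pm$.
\item[(b)] The derivatives $\p_t,\p_\theta,\p_y$ are bounded from index $j$ to index $j-1$. The trace at $y=0$ is bounded from $\cA^0_\pm$ to $\cB^0$.
\item[(c)] For $j\in\{0,-1\}$ we have $\|\phi_1\phi_2\|_j\le\|\phi_1\|_0\|\phi_2\|_j$. Each factor may lie in an $\cA$-space or a $\cB$-space. The product lies in $\cA^j_\pm$ if at least one factor lies in an $\cA$-space.
\item[(d)] Each real $\psi\in\cB^1$ has a $C^1$ limit as $t\uparrow0$. Let $\mathcal T\psi$ be this limit minus its mean. Then $\mathcal T$ is bounded into $\cW$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\cK$ we have $|\tau|+|k|\le Cn$. So a derivative of order $l$ of $\phi\in\cA^j_\pm$ is bounded by
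\[
C^{l}\,e^{-\mu|y|}\,\|\phi\|_j\,\sup_{n\ge\kappa}n^{l-j}e^{nt},
\]
and similarly for $\cB^j$. This gives the analyticity and the decay, and it shows that $\|\cdot\|_j$ is a norm. An absolutely convergent series is represented on the disjoint union of the parameter spaces, so the spaces are complete. Conjugation corresponds to the reflection of $\cK$. Parts (b) and (d) follow from the definitions and dominated convergence.

For (c), represent the product on $S_1\times S_2$. The frequencies add. The Leibniz rule and the binomial theorem give
\[
|\hat\phi_1\hat\phi_2|_{n_1+n_2}\le|\hat\phi_1|_{n_1}|\hat\phi_2|_{n_2},
\]
and $(n_1+n_2)^j\le n_2^j$. If one factor is independent of $y$, use that $|\cdot|_n$ is nonincreasing in $n$.
\end{proof}

\subsection{Solvability of the linearized problem}

\begin{lem}\label{halfline}
Let $(\tau,k)\in\cK$, $h\in\C$ and $|F|_n<\infty$. On either half-line, \eqref{lin} has a unique decaying solution with $v_3(0)=h$. It satisfies
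\[
|(\sigma,v,b)|_n\le C\big(|h|+n^{-1}|F|_n\big),
\]
where $C$ does not depend on $(\tau,k)$.
\end{lem}

\begin{proof}
We treat $y\ge0$; the other side is the same. By Lemma \ref{reduce}, $\mathbf z=(v_3,q)$ solves $\mathbf z'=\mathsf M\mathbf z+\Phi$ with $|\Phi|_n\le C|F|_n$. By \eqref{elliptic}, the projections $\mathsf P_\pm=\frac12(I\pm\mathsf M/m)$ are uniformly bounded. The decaying solutions are
\[
\mathbf z(y)=e^{-my}\mathbf z_0+\int_0^ye^{-m(y-y')}\mathsf P_-\Phi\,dy'-\int_y^\infty e^{-m(y'-y)}\mathsf P_+\Phi\,dy',
\]
with $\mathbf z_0$ in the range of $\mathsf P_-$. By \eqref{elliptic}, the first component of such a vector is comparable to its norm. So the condition $v_3(0)=h$ determines $\mathbf z_0$.

Let $N_l=(Kn)^{-l}\sup_ye^{\mu y}|\p_y^l\mathbf z|$. Since $\re m-\mu\ge c_0n$, we get
\[
N_0\le C(|h|+n^{-1}|\Phi|_n).
\]
Differentiating the ODE gives $N_{l+1}\le\frac12N_l+(Kn)^{-1}|\Phi|_n$. This bounds $|\mathbf z|_n$, and \eqref{alg} bounds the remaining components.
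\end{proof}

Let $X$ and $Y$ be the spaces of real-valued elements of
\[
(\cA^0_+)^7\times(\cA^0_-)^7\times\cB^1\qquad\text{and}\qquad(\cA^{-1}_+)^7\times(\cA^{-1}_-)^7\times(\cB^0)^3\times\cW .
\]
For $\mathbf x=((\sigma,v,b)^+,(\sigma,v,b)^-,\psi)\in X$, let $\mathcal L\mathbf x\in Y$ consist of the left sides of \eqref{lin} and \eqref{linbc}, written as differential operators, followed by $\mathcal T\psi$.

\begin{prop}\label{onto}
The bounded operator $\mathcal L:X\to Y$ is onto.
\end{prop}

\begin{proof}
Let $(F^+,F^-,h_+,h_-,h_0,\psi_*)\in Y$. The differential operators have real coefficients, so we may take real parts after each step.

\medskip
\noindent\textbf{Step 1: The interior and kinematic equations.}
Take $\psi=0$. Represent $F^\pm$ and $h_\pm$ on a common parameter space, and apply Lemma \ref{halfline} at each $\zeta$ with $v_3^\pm(0)=-\hat h_\pm$. The solution formula is measurable in $\zeta$. Integrating in $\zeta$ gives an element of $X$ that solves the interior and kinematic equations. It remains to treat the case $F^\pm=0$, $h_\pm=0$.

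\medskip
\noindent\textbf{Step 2: The pressure jump.}
Call $(\tau,k)\in\cK$ \emph{resonant} if $k\ge1$ and $|\tau-k\omega_l|<rk$ for some $l$, or if its reflection has this property. At non-resonant points,
\begin{equation}\label{lower}
|D(\tau,k\xi)|\ge C^{-1}n .
\end{equation}
Indeed, the corresponding points $n^{-1}(\tau,k\xi)$ have compact closure. By the choice of the $\omega_l$ and by \eqref{Dsym}, $D$ does not vanish on that closure.

If $(\tau_0,k)$ is resonant with $k\ge1$, then Cauchy's formula gives
\[
E_{\tau_0,k}=\frac1{2\pi i}\oint_{|\tau-k\omega_l|=2rk}\frac{E_{\tau,k}}{\tau-\tau_0}\,d\tau .
\]
The circle consists of non-resonant points of $\cK$, and the measure on it has total variation at most $2$. The conjugate formula handles $k\le-1$. Inserting these formulas into a representation of $h_0$, we obtain a representation
\[
h_0=\int_SE_{\tau,k}\,\hat h_0\,d\zeta,\qquad\int_S|\hat h_0|\,d\zeta<\infty,
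\]
that uses only non-resonant frequencies.

By \eqref{mode} and Lemma \ref{halfline}, the mode $E_{\tau,k}\,\mathbf e(\tau,k\xi)$ has norm at most $Cn$. Hence, by \eqref{lower}, the function
\[
-\int_SE_{\tau,k}\,\mathbf e(\tau,k\xi)\,\frac{\hat h_0}{D(\tau,k\xi)}\,d\zeta
\]
has finite norm. It solves the homogeneous interior and kinematic equations, and its pressure jump is $h_0$.

\medskip
\noindent\textbf{Step 3: The final profile.}
We may now assume that only $\psi_*=\sum\psi_ke^{ik\theta}$ is nonzero. For $k\ge1$ we have $D(k\omega_1,k\xi)=0$. The series
\[
2\re\sum_{k\ge1}\psi_k\,E_{k\omega_1,k}\,\mathbf e(k\omega_1,k\xi)
\]
converges in $X$, and $\mathcal L$ maps it to $(0,\dots,0,\psi_*)$.
\end{proof}

\subsection{The nonlinear problem}

We use the theorem of Graves \cite{Graves} in the following form. Let $\cF$ be a $C^1$ map from a neighborhood of $0$ in a Banach space to another Banach space. If $\cF(0)=0$ and $\cF'(0)$ is onto, then $\cF$ maps every neighborhood of $0$ onto a set that contains a neighborhood of $0$.

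\begin{proof}[Proof of Theorem \ref{nonlinear}]
(i) Write the first three equations of \eqref{MHD} in the coordinates $(t,x',y)$. This replaces $\p_3$ by $\p_y$, and $\p_j$ by $\p_j-(\p_j\psi)\p_y$ for $j=t,1,2$. Divide the momentum and mass equations by $\bar\rho$, and the induction equation by $\sqrt{\bar\rho}$. Let $\cF(\mathbf x)$ consist of the residuals of these equations, ordered as in \eqref{lin}, followed by
\[
\p_t\psi-u^\pm\cdot N|_{y=0},\qquad (P^+-P^-)|_{y=0},\qquad\mathcal T\psi .
\]

Each interior term is a first derivative of $(\sigma,v,b)$ multiplied by a convergent power series in $(\sigma,v,b,\p_t\psi,\p_\theta\psi)$. The three boundary expressions are convergent power series in the traces of the same quantities, without constant term. By Lemma \ref{spaces}, $\cF$ is an analytic map from a neighborhood of $0$ in $X$ to $Y$. It satisfies $\cF(0)=0$ and $\cF'(0)=\mathcal L$. By Proposition \ref{onto} and the theorem of Graves, the equation
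\[
\cF(\mathbf x)=(0,\dots,0,\psi_*)
\]
has a small solution for every small $\psi_*\in\cW$. Its density is positive. Lemma \ref{spaces} gives the analyticity and the limits as $t\to-\infty$ and $t\uparrow0$.

It remains to check the two magnetic constraints. By the kinematic condition, particle paths stay in their phase, and paths on the interface stay on it. The mass and induction equations give
\[
D_t(\rho^{-1}\dive B)=0,\qquad [D_t,\rho^{-1}B\cdot\nabla]=0 .
\]
Since $\dive B\to0$ uniformly as $t\to-\infty$, the first identity gives $\dive B=0$.

Apply the second identity to $x_3-\psi$. The function $D_t(x_3-\psi)$ vanishes on the interface, so its gradient there is $(\p_3u\cdot N)N$. On each side of the interface we obtain
\[
D_t(\rho^{-1}B\cdot N)=(\p_3u\cdot N)\,\rho^{-1}B\cdot N .
\]
The coefficient is integrable as $t\to-\infty$, and $B\cdot N\to0$. Hence $B^\pm\cdot N=0$.

\medskip
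(ii) Apply (i) with
\[
\psi_*(\theta)=\delta\sum_{l\ge1}l^{-2}2^{-l}\cos(2^l\theta)
\]
and $\delta>0$ small. This function lies in $\cW$ but in no $H^{1+\gamma}$ with $\gamma>0$. By Fatou's lemma, $\|\psi(t)\|_{H^{1+\gamma}}\to\infty$ as $t\uparrow0$.

Problem \eqref{MHD}--\eqref{BC} is invariant under time translations and space-time dilations. For integers $j\ge1$, set
\[
(\rho_j,u_j,B_j)(t,x)=(\rho,u,B)(jt-\sqrt j,\,jx),\qquad\psi_j(t,x')=j^{-1}\psi(jt-\sqrt j,\,jx').
\]
These are periodic analytic solutions for $t<T_j=j^{-1/2}$, and their interfaces blow up at $T_j$ as stated. By Lemma \ref{spaces}(a), each derivative of order $l$ of the perturbation at $t=0$ is $O(j^le^{-\kappa\sqrt j/2})$, with a factor $e^{-\mu|y|}$ for the interior unknowns. This tends to zero for every $l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fail}]
Fix $\eps>0$. Since $\ju\notin\Pi_A$, the sheet is unstable by Theorem \ref{main}. Take the solution constructed in the proof of Theorem \ref{nonlinear}(ii), with $j$ sufficiently large in terms of $\eps$.
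\end{proof}

\begin{thebibliography}{99}
\bibitem{Axford} W. I. Axford. Note on a problem of magnetohydrodynamic stability. \emph{Canad. J. Phys.} 40 (1962).
\bibitem{CO} R. E. Caflisch and O. F. Orellana. Singular solutions and ill-posedness for the evolution of vortex sheets. \emph{SIAM J. Math. Anal.} 20 (1989).
\bibitem{CW} G.-Q. Chen and Y.-G. Wang. Existence and stability of compressible current-vortex sheets in three-dimensional magnetohydrodynamics. \emph{Arch. Ration. Mech. Anal.} 187 (2008).
\bibitem{CMST} J.-F. Coulombel, A. Morando, P. Secchi and P. Trebeschi. A priori estimates for 3D incompressible current-vortex sheets. \emph{Comm. Math. Phys.} 311 (2012).
\bibitem{DR} J. Duchon and R. Robert. Global vortex sheet solutions of Euler equations in the plane. \emph{J. Differential Equations} 73 (1988).
\bibitem{DG} S. Duhau and J. Gratton. Effect of compressibility on the stability of a vortex sheet in an ideal magnetofluid. \emph{Phys. Fluids} 16 (1973).
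\bibitem{Fejer} J. A. Fejer. Hydromagnetic stability at a fluid velocity discontinuity between compressible fluids. \emph{Phys. Fluids} 7 (1964).
\bibitem{GG} A. G. Gonz\'alez and J. Gratton. The Kelvin--Helmholtz instability in a compressible plasma: the role of the orientation of the magnetic field with respect to the flow. \emph{J. Plasma Phys.} 51 (1994).
\bibitem{Graves} L. M. Graves. Some mapping theorems. \emph{Duke Math. J.} 17 (1950).
\bibitem{LL} L. D. Landau and E. M. Lifshitz. \emph{Electrodynamics of Continuous Media}, 2nd ed. Pergamon, 1984.
\bibitem{LindbladLuo} H. Lindblad and C. Luo. A priori estimates for the compressible Euler equations for a liquid with free surface boundary and the incompressible limit. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{LZ} H. Lindblad and J. Zhang. Anisotropic regularity of the free-boundary problem in compressible ideal magnetohydrodynamics. arXiv:2106.12173.
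\bibitem{LX} S. Liu and Z. Xin. Local well-posedness of the incompressible current-vortex sheet problems. \emph{Adv. Math.} (2025).
\bibitem{MTT} A. Morando, Y. Trakhinin and P. Trebeschi. Stability of incompressible current-vortex sheets. \emph{J. Math. Anal. Appl.} 347 (2008).
\bibitem{PK} Z.-Y. Pu and M. G. Kivelson. Kelvin--Helmholtz instability at the magnetopause: solution for compressible plasmas. \emph{J. Geophys. Res.} 88 (1983).
\bibitem{Ryutova} M. P. Ryutova. Negative-energy waves in a plasma with structured magnetic fields. \emph{Sov. Phys. JETP} 67 (1988).
\bibitem{SWZ} Y. Sun, W. Wang and Z. Zhang. Nonlinear stability of the current-vortex sheet to the incompressible MHD equations. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{Syr} S. I. Syrovatskii. The stability of tangential discontinuities in a magnetohydrodynamic medium. \emph{Zh. Eksp. Teor. Fiz.} 24 (1953).
\bibitem{T05} Y. Trakhinin. Existence of compressible current-vortex sheets: variable coefficients linear analysis. \emph{Arch. Ration. Mech. Anal.} 177 (2005).
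\bibitem{T09} Y. Trakhinin. The existence of current-vortex sheets in ideal compressible magnetohydrodynamics. \emph{Arch. Ration. Mech. Anal.} 191 (2009).
\bibitem{TW} Y. Trakhinin and T. Wang. Well-posedness of free boundary problem in non-relativistic and relativistic ideal compressible magnetohydrodynamics. \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem{WY} Y.-G. Wang and F. Yu. Stabilization effect of magnetic fields on two-dimensional compressible current-vortex sheets. \emph{Arch. Ration. Mech. Anal.} 208 (2013).
\bibitem{Zhang19} J. Zhang. A priori estimates for the free-boundary problem of compressible resistive MHD equations and incompressible limit. arXiv:1911.04928.
\bibitem{Zhang24} J. Zhang. On the incompressible limit of current-vortex sheets with or without surface tension. arXiv:2405.00421.
\end{thebibliography}

\end{document}
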